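\documentclass[12pt]{article}
\usepackage[margin=0.8in]{geometry}
\usepackage{amssymb,amsmath,amsthm}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\Ha}{\mathcal{H}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dist}{dist}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defn}[thm]{Definition}

\begin{document}

\title{UNIQUENESS OF BLOW-DOWNS AND RATES OF CONVERGENCE FOR (NON)LOCAL PHASE TRANSITIONS}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider phase transition energies whose kinetic term is either the $p$-Dirichlet integral or the Gagliardo energy of $W^{s,p}$ with $sp>1$. The double-well potential may be arbitrarily degenerate. In every dimension, we show that the positive phase of a minimizer agrees in $B_R$ with an exact perimeter minimizer up to a set of measure $CR^{n-\delta}$. No assumption is made on the singularities of the latter.

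From this we derive an asymptotic monotonicity formula, and we prove that an entire minimizer has only one blow-down as soon as one of its blow-downs is smooth away from the origin. An analogous statement holds for cylindrical blow-downs of monotone minimizers. Hence all minimizers in $\R^8$, and all monotone minimizers in $\R^9$, have a unique tangent cone at infinity. For the Allen--Cahn equation these are the first dimensions in which one-dimensional symmetry fails.
\end{abstract}

\section{Introduction}

The coexistence of two phases is commonly described by a function $u$ with values in $[-1,1]$ which minimizes
\begin{equation}\label{AC}
\int_\Omega|\nabla u|^p\,dx+\int_\Omega W(u)\,dx,
\end{equation}
where $W$ vanishes only at $\pm1$. When long-range interactions matter, the first term is replaced by a Gagliardo energy of order $s\in(0,1)$. If $sp>1$, the interface between the phases is expected to resemble an area-minimizing hypersurface at large scales.

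Two kinds of results support this picture. The first is $\Gamma$-convergence to the perimeter, see \cite{MM,SV12}. The second is the density estimates of Caffarelli and C\'ordoba \cite{CC95}, which turn convergence in measure into uniform convergence of the interfaces. They were extended to nonlocal energies in \cite{SV14}. Degenerate potentials were treated by Savin and Zhang \cite{SZ} in the local case, and by Dipierro, Farina, Giacomin and Valdinoci \cite{DFGV} for all $s$ and $p$.

These results identify limits along subsequences. They do not say how far an interface is from a minimal surface, nor whether different subsequences give the same limit.

Much more is known near flat interfaces. For the classical model, Savin \cite{Sav09} proved that entire minimizers are one-dimensional if $n\le7$, and so are monotone solutions with limits $\pm1$ if $n\le 8$. See \cite{VSS,Sav18} for the $p$-Laplacian and the fractional Laplacian, \cite{OAI} for the removal of the limit assumption, and \cite{CC06,WW} for estimates on smooth layers.

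In higher dimensions the limit surfaces can be singular. There are nonplanar minimizers in $\R^8$ \cite{LWW} and nonplanar monotone minimizers in $\R^9$ \cite{dPKW}. Modica's monotonicity formula \cite{Mod} shows that their blow-downs are minimizing cones of equal density. However, as Farina points out in \cite[Remark 2]{Far}, the cone might depend on the sequence of scales. Results on such minimizers, for instance \cite{LS}, start from a prescribed asymptotic cone.

For nonlocal energies, even the conical shape of blow-downs requires an argument. The monotonicity formula of \cite{CGS} is for local equations. The one of \cite{CC14} needs $p=2$, and for $s>1/2$ it does not have the scaling of area.

Here we treat both questions, simultaneously for all local and nonlocal energies with $sp>1$. Theorem~\ref{rate} gives an algebraic rate in the sharp-interface limit, in every dimension and across arbitrary singularities. Theorem~\ref{mono} gives a monotonicity formula up to an algebraic error. Theorem~\ref{uniq} and Corollary~\ref{eight} give the counterpart for phase transitions of Simon's theorem on the uniqueness of tangent cones \cite{Sim83,Sim85}. As far as we know, Theorems~\ref{rate} and~\ref{uniq} are new already for \eqref{AC} with $p=2$ and $W(u)=(1-u^2)^2$.

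The proofs never use the Euler--Lagrange equation of $u$. All the regularity theory is carried out on the approximating minimal surfaces, which is why neither smoothness nor nondegeneracy of $W$ is needed.

\section{Mathematical framework and main results}

Let $n\ge2$, $p\in(1,+\infty)$ and $s\in(1/p,1]$, and set $q:=sp>1$. The potential $W:[-1,1]\to[0,+\infty)$ is a Borel function which vanishes exactly at $\pm1$. We assume that, for some $\Lambda\ge1$,
\begin{equation}\label{W}
W(t)\le\Lambda W(t')\qquad\text{whenever }0\le t'\le t\le1\ \text{ or }\ -1\le t\le t'\le0.
\end{equation}
Thus $W$ is bounded, and it is bounded away from zero on compact subsets of $(-1,1)$. Condition \eqref{W} holds if $W$ is comparable to $(1-t^2)^m$ for some $m>0$, which covers the model potentials of \cite{DFGV}. It also holds for every continuous double well which is monotone near $\pm1$, however flat.

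For $u:\R^n\to[-1,1]$ we set $\E(u,\Omega):=\mathcal K(u,\Omega)+\int_\Omega W(u)\,dx$, where
\[
\mathcal K(u,\Omega):=\frac12\iint_{\R^{2n}\setminus(\R^n\setminus\Omega)^2}\frac{|u(x)-u(y)|^p}{|x-y|^{n+q}}\,dx\,dy\quad\text{if }s<1,\qquad
\mathcal K(u,\Omega):=\int_\Omega|\nabla u|^p\,dx\quad\text{if }s=1.
\]
Normalizing factors such as $1-s$ can be absorbed into $W$.

\begin{defn}
A function $u$ is a minimizer in $\Omega$ if, for every ball $B\Subset\Omega$, we have $\E(u,B)<+\infty$ and $\E(u,B)\le\E(v,B)$ for all $v:\R^n\to[-1,1]$ which agree with $u$ outside a compact subset of $B$.

If $\Omega=\R^n$, a blow-down of $u$ is any limit in $L^1_{\rm loc}$ of the sets $R_k^{-1}\{u>0\}$, with $R_k\to+\infty$.
\end{defn}

The level $0$ plays no special role. By \eqref{bound} below, the set $\{|u|\le\theta\}\cap B_R$ has measure $O(R^{n-1})$ for every $\theta<1$.

We write $P(F,\Omega)$ for the perimeter of $F$ in $\Omega$, and $\partial F$ for the support of the perimeter measure. For $g:\R\to[-1,1]$ let
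\[
Dg(t):=\frac{K}{2}\int_\R\frac{|g(t)-g(t')|^p}{|t-t'|^{1+q}}\,dt',\qquad K:=\int_{\R^{n-1}}(1+|\xi|^2)^{-\frac{n+q}2}\,d\xi,
\]
if $s<1$, and $Dg:=|g'|^p$ if $s=1$. The surface tension is
\[
\sigma:=\inf\Big\{\int_\R\big(Dg+W(g)\big)\,dt\ :\ g=\pm1\text{ near }\pm\infty\Big\}.
\]

\subsection{Approximation by minimal surfaces}

\begin{thm}[Rate in the sharp-interface limit]\label{rate}
There exist $\delta\in(0,1)$, depending only on $n$ and $sp$, and $R_0,C>0$, depending only on $n,s,p,W$, with the following property.

If $R\ge R_0$ and $u$ is a minimizer in $B_{10R}$, then there is a perimeter minimizer $F$ in $B_R$ such that
\begin{equation}\label{L1}
\big|(\{u>0\}\triangle F)\cap B_R\big|\le CR^{n-\delta}
\end{equation}
and, for all $r\in[R/4,R/2]$,
\begin{equation}\label{sandwich}
\sigma P(F,B_{r-R^{1-\delta}})-CR^{n-1-\delta}\le\E(u,B_r)\le\sigma P(F,B_{r+R^{1-\delta}})+CR^{n-1-\delta}.
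\end{equation}
\end{thm}

Whenever density estimates are available, as in \cite{CC95,SV14,DFGV}, the uniform convergence of the interface also becomes quantitative.

\begin{cor}\label{haus}
In Theorem~\ref{rate}, let $u$ be continuous and let $\theta\in[0,1)$. Assume that $|\{\pm u>0\}\cap B_r(x)|\ge c_1r^n$ for both signs whenever $x\in B_{R/2}$, $|u(x)|\le\theta$ and $r\in[r_1,R/2]$.

Then $\{|u|\le\theta\}\cap B_{R/2}$ lies within distance $CR^{1-\delta/n}$ of $\partial F$, and $\partial F\cap B_{R/2}$ lies within the same distance of $\{u=0\}$. Here $C$ and $R_0$ depend also on $c_1$ and $r_1$.
\end{cor}

\subsection{Blow-downs of entire minimizers}

\begin{thm}[Asymptotic monotonicity formula]\label{mono}
If $u$ is a minimizer in $B_{20R}$ and $R_0\le r\le R$, then
\begin{equation}\label{monoeq}
\frac{\E(u,B_r)}{r^{n-1}}\le\frac{\E(u,B_R)}{R^{n-1}}+Cr^{-\delta}.
\end{equation}
If $u$ is a minimizer in $\R^n$, then $\Theta:=\lim_{R\to+\infty}R^{1-n}\E(u,B_R)$ exists and is finite. Every diverging sequence of scales has a subsequence along which a blow-down exists. Every blow-down is a perimeter minimizing cone $\mathbf C$ with $\sigma P(\mathbf C,B_1)=\Theta$.
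\end{thm}

Our main result is the following. In the case $j=0$ no monotonicity is assumed.

\begin{thm}[Uniqueness of the blow-down]\label{uniq}
Let $n\ge3$ and $j\ge0$. Let $u$ be a minimizer in $\R^n$ which is monotone along $j$ directions spanning $\{0\}\times\R^j$. Assume that one blow-down of $u$ is $\mathbf C=\mathcal C\times\R^j$, where $\mathcal C\subset\R^{n-j}$ is a cone whose boundary is nonempty and smooth away from the origin.

Then $R^{-1}\{u>0\}\to\mathbf C$ in $L^1_{\rm loc}$ as $R\to+\infty$. If $j=0$, there are moreover $\alpha>0$ and $C_u>0$ such that
\begin{equation}\label{lograte}
\big|(\{u>0\}\triangle\mathbf C)\cap B_R\big|\le C_u\,R^n(\log R)^{-\alpha}\qquad\text{for all }R\ge2.
\end{equation}
\end{thm}

No integrability, strict stability or strict minimality is required of $\mathcal C$. For this reason the next statement is unconditional.

\begin{cor}\label{eight}
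Let $n\ge3$, and let $u$ be a minimizer in $\R^n$ which is monotone along $\max\{n-8,0\}$ linearly independent directions. Then $u$ has exactly one blow-down. In particular, this holds for every minimizer in $\R^8$ and for every monotone minimizer in $\R^9$.
\end{cor}

Monotone solutions of the Allen--Cahn equation with limits $\pm1$ are minimizers, by \cite{AAC}. So Corollary~\ref{eight} applies to all such counterexamples to De Giorgi's conjecture in $\R^9$. We do not treat the range $sp\le1$, and we do not claim that $\delta$ is optimal.

\medskip

Theorem~\ref{rate} and Corollary~\ref{haus} are proved in Section~\ref{s3}, and Theorem~\ref{mono} in Section~\ref{s4}. Section~\ref{s5} contains the proofs of Theorem~\ref{uniq} and Corollary~\ref{eight}. A purely geometric ingredient is proved in Appendix~\ref{app}.

\section{Proof of Theorem~\ref{rate} and Corollary~\ref{haus}}\label{s3}

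We first show that the positive phase is close to a set which minimizes the perimeter up to an algebraic error. The next result, proved in Appendix~\ref{app}, then provides an exact minimizer.

\begin{prop}\label{stab}
There exist $\kappa\in(0,1)$ and $C$, depending only on $n$, with the following property. Let $\tau>0$, and let $G$ have finite perimeter in $B_4$. Assume that $P(G,B_4)\le P(G',B_4)+\tau$ whenever $G\triangle G'\Subset B_4$. Then there is a perimeter minimizer $F$ in $B_1$ with $|(G\triangle F)\cap B_1|\le C\tau^\kappa$.
\end{prop}

Stability inequalities with the sharp exponent are known around smooth minimizers and around cones, see \cite{DPM,Niu}. We need a constant which is uniform over all minimizers, but any exponent will do.

\subsection{Notation and preliminary estimates}

We set $\eps:=1/R$, assumed small, and replace $u$ by $u(\cdot/\eps)$. Then $u$ minimizes in $B_{10}$ the energy
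\[
\E_\eps(u,\Omega):=\eps^{q-1}\mathcal K(u,\Omega)+\eps^{-1}\int_\Omega W(u)\,dx,
\]
which is $\eps^{n-1}$ times the original one. Let $Du(x):=\frac12\int_{\R^n}|u(x)-u(y)|^p|x-y|^{-n-q}dy$ if $s<1$, and $Du:=|\nabla u|^p$ if $s=1$. The energy density is
\[
e_u:=\eps^{q-1}Du+\eps^{-1}W(u).
\]
We define $e_g$ in the same way for functions of one variable. By scaling, $\sigma$ is also the infimum of $\int_\R e_g$.

We use the small parameters
\[
\ell:=\eps^{1-1/q},\qquad\tau:=\ell^{1/24},\qquad h:=\tau^6,\qquad b:=\tau^2.
\]
Note that $\eps\le\ell$, $(\eps/\ell)^{q-1}=\ell$ and $\eps^{q-1}b^{-q}\le\tau$. Hence interactions at distance larger than $b$ contribute at most $C\tau$ to an energy density. In particular, for every $w$ and $r\le 9$,
\begin{equation}\label{dens}
\int_{B_r}e_w\le\E_\eps(w,B_r)\le\int_{B_{r+b}}e_w+C\tau.
\end{equation}

The \emph{cutoff across $[\rho,\rho+t]$} is the function $\theta(x):=\min\{(|x|-\rho)_+/t,1\}$. It satisfies
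\begin{equation}\label{cutoff}
D\theta(x)\le C\big(t+\big||x|-\rho\big|\big)^{-q}.
\end{equation}

We recall the standard bound
\begin{equation}\label{bound}
\E_\eps(u,B_9)\le C.
\end{equation}
To see it, let $\psi:=2\theta-1$, with $\theta$ the cutoff across $[9+\eps,9+2\eps]$, and let $B:=B_{19/2}$. By \eqref{cutoff} and $q>1$, we have $\E_\eps(\psi,B)\le C$. By the convexity of $|\cdot|^p$,
\[
\E_\eps(\min\{u,\psi\},B)+\E_\eps(\max\{u,\psi\},B)\le\E_\eps(u,B)+\E_\eps(\psi,B).
\]
Since $\min\{u,\psi\}$ is a competitor for $u$, the energy of $\max\{u,\psi\}$ is bounded. This function equals $u$ in $B_{9+\eps}$. The interaction of $B_9$ with the complement of $B_{9+\eps}$ contributes at most $C$, and \eqref{bound} follows.

Let $E:=\{u>0\}$ and $f:=\varphi_h*\chi_E$, where $\varphi_h$ is a standard mollifier supported in $B_h$. We have
\begin{equation}\label{jump}
|\chi_E(x+z)-\chi_E(x)|\le2^p|u(x+z)-u(x)|^p+CW(u(x)).
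\end{equation}
We integrate in $x$ and average over $z\in B_\eps$. By \eqref{bound}, the result is at most $C\eps$. Writing $z=z'+(z-z')$ and averaging over $z'\in B_{\eps/2}$, we get the same bound for each $z\in B_{\eps/2}$. By the triangle inequality,
\begin{equation}\label{fclose}
\int_{B_8}|f-\chi_E|\,dx\le Ch.
\end{equation}
In one dimension, for an admissible profile, the integral in $x$ of the left-hand side of \eqref{jump} is at least $|z|$. This shows that $\sigma>0$.

The next lemma completes a piece of a one-dimensional function to a full profile.

\begin{lem}\label{ramp}
Let $g:\R\to[-1,1]$ and $t_1<t_2$. Set $w_i:=1$ if $g(t_i)>0$, and $w_i:=-1$ otherwise. Let $\tilde g$ agree with $g$ in $[t_1,t_2]$, pass linearly from $g(t_i)$ to $w_i$ on the two adjacent intervals of length $\ell$, and be constant beyond them. Then
\[
\int_\R e_{\tilde g}\le\int_{t_1}^{t_2}e_g+C\ell\,\big(1+e_g(t_1)+e_g(t_2)\big).
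\]
\end{lem}

\begin{proof}
By \eqref{W}, the potential energy of the ramp at $t_i$ is at most $\Lambda\ell e_g(t_i)$. If $s=1$, its kinetic energy is at most $(\eps/\ell)^{q-1}=\ell$.

Let $s<1$. Pairs $t,t'>t_2$ contribute at most $C\ell^{1-q}$ to the double integral, and so do pairs $t,t'<t_1$. For pairs separated by $t_1$ or $t_2$, we insert the values $g(t_1)$, $g(t_2)$ and use the triangle inequality. After one integration, the resulting terms are bounded by multiples of
\[
\int_0^{+\infty}\min\{t/\ell,1\}^p\,t^{-q}\,dt\le C\ell^{1-q},\qquad I_i:=\int_{t_1}^{t_2}\frac{|g(t)-g(t_i)|^p}{|t-t_i|^q}\,dt,
\]
and $|g(t_1)-g(t_2)|^p(t_2-t_1)^{1-q}\le C(I_1+I_2)$. Splitting at $|t-t_i|=\ell$ gives $I_i\le C\ell Dg(t_i)+C\ell^{1-q}$. It remains to multiply by $\eps^{q-1}$.
\end{proof}

\subsection{A lower bound for the energy}

We reduce to one dimension by slicing along oblique lines, in the spirit of \cite{AB}.

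\begin{lem}\label{lower}
For all $r\le8$ we have $\ \sigma\int_{B_r}|\nabla f|\le\int_{B_{r+h}}e_u+Ch$.
\end{lem}

\begin{proof}
Let $g:\R\to[-1,1]$ and $0\le\phi\in C_c^\infty(\R)$. If $w_1\ne w_2$ in Lemma~\ref{ramp}, then $\int e_{\tilde g}\ge\sigma$. We apply this to each component $(t_1,t_2)$ of $\{\phi>\lambda\}$ and integrate in $\lambda$. The coarea formula gives
\begin{equation}\label{oned}
\sigma\Big|\int_{\{g>0\}}\phi'\Big|\le\int\phi\,e_g+C\ell\int|\phi'|\,(1+e_g).
\end{equation}

Fix a unit vector $\nu$. For $\xi\in\nu^\perp$, let $e^\xi(x)$ be the energy density at $t=0$ of $t\mapsto u(x+t(\nu+\xi))$. Let $\pi$ be the probability measure $K^{-1}(1+|\xi|^2)^{-(n+q)/2}d\xi$ on $\nu^\perp$ if $s<1$, and the Dirac mass at $0$ if $s=1$. The substitution $y=x+t(\nu+\xi)$ shows that $e_u=\int e^\xi\,d\pi(\xi)$.

Let $0\le\phi\in C_c^\infty(B_9)$. Integrating \eqref{oned} over the lines $x'+\R(\nu+\xi)$, with $x'\in\nu^\perp$, we find
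\[
\sigma\int_E(\nu+\xi)\cdot\nabla\phi\le\int\phi\,e^\xi+C\ell\,(1+|\xi|)\int|\nabla\phi|\,(1+e^\xi).
\]
We integrate this with respect to $\pi$ over $\{|\xi|\le\ell^{-1/2}\}$. The term linear in $\xi$ on the left drops out by symmetry, and the omitted set has $\pi$-measure at most $C\sqrt\ell$. As $\nu$ is arbitrary,
\[
\sigma\Big|\int_E\nabla\phi\Big|\le\int\phi\,e_u+C\sqrt\ell\int|\nabla\phi|\,(1+e_u).
\]
We take $\phi=\varphi_h(x_0-\cdot)$ and integrate over $x_0\in B_r$. The claim follows from \eqref{bound}, since $\sqrt\ell/h=h$.
\end{proof}

\subsection{An upper bound for the energy}

We first construct a continuous nondecreasing profile $g$ such that
\begin{equation}\label{profile}
\{g>0\}=(0,+\infty),\qquad g(t)=\pm1\ \text{ for }\pm t\ge3h,\qquad\int_\R e_g\le\sigma+Ch.
\end{equation}
Let $dm:=p(p-1)(\beta-\alpha)^{p-2}d\alpha\,d\beta$ on $\{-1<\alpha<\beta<1\}$. For $c,c'\in[-1,1]$,
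\begin{equation}\label{cake}
(c'-c)_+^p=m\big(\{c\le\alpha,\ \beta<c'\}\big).
\end{equation}

Monotone rearrangement does not increase the energy of an admissible profile, compare \cite{AB}. This is classical for $s=1$. For $s<1$ it follows from \eqref{cake} and
\[
\big|\{t:\ g(t)\le\alpha,\ g(t+z)>\beta\}\big|\ge\Big(\int_\R\big(\chi_{\{g>\beta\}}(t+z)-\chi_{\{g>\alpha\}}(t)\big)\,dt\Big)_+,
\]
because the right-hand side is unchanged by rearrangement, and equality holds for nondecreasing $g$.

So there is a nondecreasing profile with energy at most $\sigma+h$. It is continuous since $q>1$, and after a translation it is positive exactly on $(0,+\infty)$. We pick $t_1\in(-2h,-h)$ and $t_2\in(h,2h)$ where its energy density is at most $C/h$. Then Lemma~\ref{ramp} yields \eqref{profile}.

\begin{lem}\label{upper}
Let $r\ge1/4$, $a\ge\tau$ and $r+a\le8$. Let $\Psi$ be smooth, with $|\Psi|\le\tau^{-2}$. Let $F$ minimize $P(F,B_{r+a})+\int_F\Psi$ under compactly supported perturbations, and assume that $P(F,B_{r+a})\le C$. Then
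\[
\E_\eps(u,B_r)\le\sigma P(F,B_{r+a})+C\tau+\frac Ca\,\big|(E\triangle F)\cap(B_{r+a}\setminus B_r)\big|.
\]
\end{lem}

\begin{proof}
\emph{Step 1: a layer around $\partial F$.} Let $d$ be the signed distance to $\partial F\cap B_{r+a}$, positive in $F$. Set $v:=g(d)$ in $B_{r+a}$, with $g$ as in \eqref{profile}, and $v:=u$ elsewhere. We claim that
\begin{equation}\label{layer}
\int_{B_{r+a-2b}}e_v\le\sigma P(F,B_{r+a})+C\tau.
\end{equation}

Let $B':=B_{r+a-b}$, and let $x\in B'$ with $0<|d(x)|\le3h$. A point $y\in\partial F$ nearest to $x$ is touched by a ball. Its tangent cones are therefore half-spaces, and $\partial F$ is smooth near $y$, with mean curvature at most $\tau^{-2}$ in absolute value. At $t=d(x)$, the Jacobian of the normal map $(y,t)\mapsto y+t\nu(y)$ is $\prod_i(1-t\kappa_i(y))$, where the $\kappa_i$ are the principal curvatures. The factors are nonnegative. By the arithmetic-geometric mean inequality, the product is at most $(1+3h\tau^{-2})^{n-1}$. The area formula gives
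\begin{equation}\label{tube}
|B'\cap\{t_1<d<t_2\}|\le A\,(t_2-t_1)\quad\text{for }-3h\le t_1<t_2\le3h,
\end{equation}
where $A:=(1+C\tau)P(F,B_{r+a})$. Hence $\int_{B'}W(v)\le A\int_\R W(g)$. If $s=1$, the gradient term is bounded in the same way.

Let now $s<1$. Given $\alpha<\beta$, set $t_\alpha:=\max\{t: g(t)\le\alpha\}$ and $T:=t_\beta-t_\alpha>0$. For $z\ne0$ let
\[
X_z:=\{x\in B':\ x+z\in B',\ v(x)\le\alpha,\ v(x+z)>\beta\}.
\]
Consider a line in the direction of $z$. If a point $x$ of the line belongs to $X_z$, then the segment $[x,x+z]$ contains a component $I$ of $\{t_\alpha<d<t_\beta\}$ on that line, along which $d$ rises from $t_\alpha$ to $t_\beta$. The points $x$ associated with a given $I$ have length at most
\[
(|z|-|I|)_+=\frac1T\Big(\int_I(z\cdot\nabla d-T)\Big)_+.
\]
Summing over $I$ and integrating over the lines, we get
\[
|X_z|\le\frac1T\int_{B'\cap\{t_\alpha<d<t_\beta\}}(z\cdot\nabla d-T)_+\,dx.
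\]
Since $|\nabla d|=1$ almost everywhere, \eqref{tube} yields
\[
\int_{\R^n}\frac{|X_z|}{|z|^{n+q}}\,dz\le A\int_{\R^n}\frac{(z_1-T)_+}{|z|^{n+q}}\,dz=AK\int_\R\frac{(t-T)_+}{|t|^{1+q}}\,dt.
\]
We integrate with respect to $m$ and use \eqref{cake} on both sides. The result is
\[
\frac12\iint_{B'\times B'}\frac{|v(x)-v(y)|^p}{|x-y|^{n+q}}\,dx\,dy\le A\int_\R Dg.
\]
The remaining interactions in \eqref{layer} occur at distance larger than $b$. So \eqref{layer} follows from \eqref{profile}.

\emph{Step 2: gluing.} Let $\hat u:=\max\{-1,\min\{2u,1\}\}$, and define $\hat v$ likewise. Given $\rho\in(r+\frac a3,r+\frac{2a}3)$, let $\theta_1,\theta_2,\theta_3$ be the cutoffs across $[\rho-2b,\rho-b]$, $[\rho,\rho+\eps]$ and $[\rho+b,\rho+2b]$. Set
\[
w:=v+\theta_1(\hat v-v)+\theta_2(\hat u-\hat v)+\theta_3(u-\hat u).
\]
Then $|w|\le1$, $w=v$ in $B_{\rho-2b}$, and $w=u$ outside $B_{\rho+2b}$. Almost everywhere outside
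\[
Z:=(E\triangle F)\cup\{|u|<1/2\}\cup\{|v|<1/2\}
\]
we have $\hat u=\hat v\in\{-1,1\}$. In the first and the third transition, $w$ is closer to the well than $v$, respectively $u$. Thus \eqref{W} and \eqref{cutoff} give
\[
e_w\le C(e_u+e_v+1)+C\eps^{q-1}\big(\eps+\big||x|-\rho\big|\big)^{-q}\chi_Z\qquad\text{in }S_\rho:=B_{\rho+4b}\setminus B_{\rho-3b}.
\]
The coefficient of $\chi_Z$ has bounded integral with respect to $\rho$. By \eqref{bound} and \eqref{layer}, the sets $\{|u|<1/2\}$ and $\{|v|<1/2\}$ have measure at most $C\eps$ in $B_{r+a-2b}$. Averaging, we find $\rho$ such that
\[
\int_{S_\rho}e_w\le\frac Ca\Big(b+\eps+\big|(E\triangle F)\cap(B_{r+a}\setminus B_r)\big|\Big).
\]
In $B_{\rho-3b}$ we have $e_w\le e_v+C\tau$. By minimality, $\E_\eps(u,B_r)\le\E_\eps(u,B_{\rho+3b})\le\E_\eps(w,B_{\rho+3b})$. We conclude by \eqref{dens}, \eqref{layer} and $b/a\le\tau$.
\end{proof}

\subsection{Completion of the proofs}

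\begin{proof}[Proof of Theorem~\ref{rate}]
By \eqref{bound}, there is $r\in[6,7]$ with $\int_{B_{r+2\tau}\setminus B_r}e_u\le C\tau$. Let $B^*:=B_{r+\tau}$. We have
\[
\int_0^1|\chi_{\{f>\lambda\}}-f|\,d\lambda=2f(1-f)\le2|f-\chi_E|.
\]
So, by the coarea formula, \eqref{fclose} and Lemma~\ref{lower}, some superlevel set $G$ of $f$ satisfies
\begin{equation}\label{G}
P(G,B^*)+\tau^{-3}\int_{B^*}|\chi_G-f|\le\int_{B^*}|\nabla f|+C\tau^3\le C.
\end{equation}

Let $\zeta:\R^n\to[0,1]$ be smooth, equal to $0$ in $B_4$ and to $1$ outside $B_5$. Let $F^*$ minimize
\[
P(F^*,B^*)+\tau^{-2}\int_{B^*}\zeta\,|\chi_{F^*}-f|
\]
among all subsets of $B^*$. Up to an additive constant, the second term is $\int_{F^*}\Psi$ with $\Psi:=\tau^{-2}\zeta(1-2f)$.

If $G\triangle G'\Subset B_4$, then by \eqref{G} the minimum is at most $P(G',B^*)+C\tau$. The choice $G'=G$ and \eqref{fclose} give $P(F^*,B^*)\le C$ and $|(E\triangle F^*)\cap(B^*\setminus B_r)|\le C\tau^2$. We now use \eqref{G}, Lemma~\ref{lower}, and Lemma~\ref{upper} with $a=\tau$. For every $G'$ as above,
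\[
\sigma P(G,B^*)\le\int_{B_{r+2\tau}}e_u+C\tau\le\E_\eps(u,B_r)+C\tau\le\sigma P(F^*,B^*)+C\tau\le\sigma P(G',B^*)+C\tau.
\]
Hence Proposition~\ref{stab} applies to $G$. It gives a perimeter minimizer $F$ in $B_1$ with
\[
|(E\triangle F)\cap B_1|+\int_{B_1}|f-\chi_F|\le C\tau^\kappa=C\eps^{2\delta},\qquad\delta:=\frac{\kappa(q-1)}{48q}.
\]
Scaling back, we obtain \eqref{L1}.

Let now $r\in[1/4,1/2]$ and $a:=\eps^\delta$. The upper bound in \eqref{sandwich} is Lemma~\ref{upper} with $\Psi=0$. For the lower bound, recall that $\chi_F$ has least gradient. So, for almost every $t\in(r-a,r-a/2)$,
\[
P(F,B_{r-a})\le\int_{B_t}|\nabla f|+\int_{\partial B_t}|f-\chi_F|\,d\Ha^{n-1}.
\]
For a suitable $t$ the last term is at most $C\eps^\delta$, and we apply Lemma~\ref{lower}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{haus}]
Let $x\in B_{R/2}$ and $r\in[r_1,R/2]$. If $|u(x)|\le\theta$ and $B_r(x)$ misses $\partial F$, then $c_1r^n\le CR^{n-\delta}$ by \eqref{L1}. If $x\in\partial F$ and $B_r(x)$ misses $\{u=0\}$, then $u$ has a sign in $B_r(x)$. The density estimates for $F$ and \eqref{L1} again give $r^n\le CR^{n-\delta}$.
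\end{proof}

\section{Proof of Theorem~\ref{mono}}\label{s4}

By summation over dyadic scales, it suffices to prove \eqref{monoeq} when $R\le2r$. We apply Theorem~\ref{rate} at scale $2R$ and set $a:=(2R)^{1-\delta}$. If $r+a\le R-a$, then \eqref{monoeq} follows from \eqref{sandwich} and the monotonicity of $t\mapsto t^{1-n}P(F,B_t)$. Otherwise $R/r\le1+CR^{-\delta}$, and it follows from $\E(u,B_r)\le\E(u,B_R)\le CR^{n-1}$.

For an entire minimizer, \eqref{monoeq} and \eqref{bound} show that $\Theta$ exists and is finite. Given $R_k\to+\infty$ and $\rho>0$, we apply Theorem~\ref{rate} at the scales $4\rho R_k$. By the compactness of perimeter minimizers and a diagonal argument, a subsequence of $R_k^{-1}\{u>0\}$ converges to a perimeter minimizer $\mathbf C$ in $\R^n$.

The perimeter measures of the approximating minimizers converge as well. So \eqref{sandwich} gives $\sigma P(\mathbf C,B_\rho)=\Theta\rho^{n-1}$ for almost every $\rho$. By the equality case of the monotonicity formula for minimal surfaces, $\mathbf C$ is a cone.\qed

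\section{Proof of Theorem~\ref{uniq} and Corollary~\ref{eight}}\label{s5}

Theorem~\ref{rate} provides a different minimal surface at each dyadic scale, and consecutive ones match up to an exponentially small error. We show that Simon's method \cite{Sim83} tolerates such errors.

\subsection{Preliminary observations}

We use the following classical fact: \emph{a nontrivial minimizing cone $\mathbf C'$ with $\mathbf C'+\omega\subset\mathbf C'$ is either a half-space or invariant under translations along $\omega$.}

Indeed, suppose that it is not invariant. By the strict maximum principle \cite{Sim87} and scaling, the sets $\partial\mathbf C'+t\omega$ are pairwise disjoint. Then $\omega$ is interior to $\mathbf C'$ and $-\omega$ is exterior to it. So $\partial\mathbf C'$ is an entire continuous minimizing graph. Such a graph is smooth, see \cite{Giu}, and a smooth cone is flat.

Let $u$ be as in Theorem~\ref{uniq}, nondecreasing along $\omega_1,\dots,\omega_j$. If $\mathbf C$ is a half-space, we may take $j=0$. Otherwise no blow-down is a half-space, since all blow-downs have the same density. In either case,
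\begin{equation}\label{allcyl}
\text{every blow-down is a cone, invariant under translations along }\{0\}\times\R^j.
\end{equation}
We write $x=(y,z)\in\R^{d+1}\times\R^j$, where $d:=n-j-1\ge2$. The link $M:=\partial\mathcal C\cap S^d$ is a smooth closed minimal hypersurface of $S^d$. It is connected by Frankel's theorem.

Let $L=2^m$ be a constant depending only on $\mathbf C$, to be fixed in Lemma~\ref{decay}. Set $E_k:=2^{-k}\{u>0\}$ and $\eps_k:=2^{-\delta k/3}$. For large $k$, Theorem~\ref{rate} gives a perimeter minimizer $F_k$ in $B:=B_{20nL}$ with
\begin{equation}\label{Fk}
|(E_k\triangle F_k)\cap B|\le C2^{-\delta k}.
\end{equation}
We also set
\[
Q:=\{\tfrac14<|y|<8,\ |z|<4\},\qquad Q':=\{1<|y|<2,\ |z|<1\},\qquad a_k:=|(E_k\triangle\mathbf C)\cap Q'|.
\]
By \eqref{allcyl}, a blow-down is determined by its intersection with $Q'$, and it is also a blow-down along dyadic scales. So we have to prove that $a_k\to0$, and we already know that
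\begin{equation}\label{slow}
\liminf_{k\to+\infty}a_k=0\qquad\text{and}\qquad a_{k+1}-a_k\to0.
\end{equation}

Along any diverging sequence of indices with $a_k\to0$, we have $F_k\to\mathbf C$. The boundaries converge smoothly on compact subsets of $B\setminus\{y=0\}$. Hence we can fix $\eta>0$ with the following property. If $k$ is large and $a_k\le2\eta$, then near $\overline Q$ the surface $\partial F_k$ is a normal graph over $\partial\mathbf C$ with small $C^3$ norm, and its derivatives of each order are bounded independently of $k$.

By \eqref{Fk} and interpolation, for $i\in\{1,m\}$,
\begin{equation}\label{match}
\partial F_{k+i}\ \text{ and }\ 2^{-i}\partial F_k\ \text{ are within }C2^{-\delta k/2}\text{ of each other in }C^1,
\end{equation}
in any fixed region where both are graphs with such uniform bounds.

\subsection{Decay in the monotone directions}

Let $\nu$ be the inner normal of $F_k$, and set $h_k:=\max_i\sup_{\partial F_k\cap Q}|\nu\cdot\omega_i|$. If $j=0$, we set $h_k:=0$. The next lemma rests on the decay of positive Jacobi fields on a nonflat cone, a mechanism familiar from the theory of entire minimal graphs \cite{Sim89,EH}.

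\begin{lem}\label{decay}
If $L$ is large and $\eta$ is small, then $h_{k+m}\le\frac12h_k+\eps_k$ for all large $k$ with $a_k\le\eta$.
\end{lem}

\begin{proof}
We may assume that $j\ge1$, so that $\mathcal C$ is not a half-space. Fix $L$, and suppose that the inequality fails along a diverging sequence with $a_k\to0$. We may assume that the same $\omega=\omega_i$ always realizes $h_{k+m}$.

Let $Q'':=\{\frac15\le|y|\le9,\ |z|\le5\}$, and let $H_k$ be the maximum of $|\nu\cdot\omega|$ on $\partial F_k\cap LQ''$. By \eqref{match}, $h_{k+m}\le H_k+o(\eps_k)$. Hence $\eps_k\le2H_k$ and $h_k\le4H_k$ for large $k$.

The function $\nu\cdot\omega$ is a Jacobi field on $\partial F_k$. Since $E_k+t\omega\subset E_k$ for $t>0$, \eqref{Fk} shows that $(F_k+t\omega)\setminus F_k$ has locally measure at most $C2^{-\delta k}$. On compact subsets of $B\setminus\{y=0\}$ this gives
\[
t\int(\nu\cdot\omega)_-\le C2^{-\delta k}+Ct^2.
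\]
We take $t=2^{-\delta k/2}$ and use the local maximum principle. This yields $(\nu\cdot\omega)_-\le C2^{-\delta k/2}=o(H_k)$.

By the Harnack inequality, a subsequence of $\nu\cdot\omega/H_k$ converges to a Jacobi field $\phi\ge0$ on the connected manifold $\partial\mathbf C\cap B\setminus\{y=0\}$. The maximum of $\phi$ in $LQ''$ is $1$, and $\phi\le4$ in $Q$. Write $r:=|y|$. By the Harnack inequality and scaling,
\[
\phi\ge c\qquad\text{on }\{r=L,\ |z|^2\le(j+1)L^2\},
\]
with $c>0$ independent of $L$.

Let $\psi>0$ be the first eigenfunction, so that $\Delta_M\psi+|A_M|^2\psi=\lambda\psi$. We have $\lambda>0$ because $M$ is not totally geodesic, and $\lambda\le(d-2)^2/4$ because $\mathcal C$ is stable. The larger root $\gamma$ of $\gamma(\gamma+d-2)+\lambda=0$ is therefore negative, and $N:=d-1+2\gamma\ge1$.

The function $r^\gamma\psi$ is a Jacobi field. Hence $\Phi:=\phi/(r^\gamma\psi)$ solves an elliptic equation without zeroth order term. On functions of $(r,z)$, its operator is $\partial_r^2+\frac Nr\partial_r+\Delta_z$. So $\log(L/r)$ is a supersolution, and
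\[
\Pi:=L^2+\frac{j}{1+N}\,r^2-|z|^2
\]
is a solution. On $\{r\le L\}$ we have $\Pi\le(j+1)L^2-|z|^2$.

We apply the maximum principle to $\Phi+t\log(L/r)-cL^{-\gamma-2}\Pi$ in $\{0<r<L,\ |z|^2<(j+1)L^2\}$, with a smaller $c$, and let $t\downarrow0$. At $r=1$ and $z=0$ we find $4\ge\phi\ge cL^{-\gamma}$. This is false if $L$ is large.
\end{proof}

\subsection{Completion of the proofs}

We recall the \L ojasiewicz--Simon inequality \cite[Theorem 3]{Sim83}. There is $\vartheta\in(0,1/2)$ such that every normal graph $M'\subset S^d$ over $M$ with small $C^3$ norm satisfies
\begin{equation}\label{LS}
\big|\Ha^{d-1}(M')-\Ha^{d-1}(M)\big|^{1-\vartheta}\le C\|H_{M'}\|_{L^2(M')}.
\end{equation}
Here $H_{M'}$ is the mean curvature of $M'$ in $S^d$.

\begin{proof}[Proof of Theorem~\ref{uniq}]
Take $k_0$ large with $a_{k_0}$ small. Let $k_1\le+\infty$ be the first later index with $a_{k_1}>\eta$. If $k_1$ is finite, then $a_{k_1}\le2\eta$ by \eqref{slow}. Below, $o(1)$ denotes quantities which tend to zero as $k_0\to+\infty$ and $a_{k_0}\to0$, uniformly for $k_0\le k\le k_1$.

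The numbers $h_{k_0},\dots,h_{k_0+m-1}$ are $o(1)$. By Lemma~\ref{decay}, there is a fixed $\mu\in(0,1)$ such that
\[
h_k+\eps_k\le e_k:=e_{k_0}\mu^{k-k_0}\quad\text{for }k_0\le k\le k_1,\qquad\text{with }e_{k_0}=o(1).
\]

Consider the slices $\Sigma_k:=\{y:\ \frac12<|y|<4,\ (y,0)\in\partial F_k\}$. The $z$-components of the normal to $\partial F_k$ are Jacobi fields bounded by $Ch_k$ in $Q$. By interior estimates, the mean curvature of $\Sigma_k$ is at most $Ce_k$. Moreover, in $Q'$ the surface $\partial F_k$ is within $Ce_k$ of $\Sigma_k\times\R^j$.

From now on $\nu$ denotes the normal to $\Sigma_k$. We define
\[
\mathcal A_k(r):=r^{1-d}\int_{\Sigma_k\cap\{|y|=r\}}\big|\nabla_{\Sigma_k}|y|\big|,\qquad
m_k:=\mathcal A_k(1)-\Ha^{d-1}(M),\qquad
D_k:=\int_{\Sigma_k\cap\{1<|y|<2\}}(y\cdot\nu)^2.
\]
Any limit of the sets $F_k$ is a blow-down. By \eqref{allcyl} and Theorem~\ref{mono}, it is a cylinder over a cone whose link has the same area as $M$. Hence
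\begin{equation}\label{mk}
m_k=o(1).
\end{equation}

\emph{Step 1: monotonicity.} The tangential divergence of $y/|y|^d$ on $\Sigma_k$ is $d(y\cdot\nu)^2/|y|^{d+2}$. Thus $\mathcal A_k(2)-\mathcal A_k(1)\ge cD_k-Ce_k$. By \eqref{match}, $|\mathcal A_{k+1}(1)-\mathcal A_k(2)|\le Ce_k$. Therefore
\begin{equation}\label{incr}
m_{k+1}-m_k\ge cD_k-Ce_k\qquad\text{for }k_0\le k<k_1.
\end{equation}

\emph{Step 2: the gradient inequality.} Let $M_k:=\Sigma_k\cap S^d$, and let $\mathbf n:=y^\top/|y^\top|$ be its conormal in $\Sigma_k$. The normal to $M_k$ in $S^d$ is $(\nu-(y\cdot\nu)y)/|y^\top|$. Hence, up to sign,
\[
|y^\top|\,H_{M_k}=\operatorname{div}_{\Sigma_k}\nu-\mathbf n\cdot\partial_{\mathbf n}\nu-(d-1)\,y\cdot\nu,
\qquad\text{while}\qquad
\partial_{\mathbf n}(y\cdot\nu)=|y^\top|\,\mathbf n\cdot\partial_{\mathbf n}\nu.
\]
Let $\beta:=1-\vartheta/2$. Since all derivatives are uniformly bounded, interpolation bounds the $C^1$ norm of $y\cdot\nu$ on $\Sigma_k\cap\{1\le|y|\le2\}$ by $CD_k^{\beta/2}$. So
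\[
|H_{M_k}|\le C(D_k^{\beta/2}+e_k)\qquad\text{and}\qquad|\mathcal A_k(1)-\Ha^{d-1}(M_k)|\le CD_k^\beta.
\]
By \eqref{LS},
\begin{equation}\label{grad}
|m_k|^\varrho\le C(D_k+e_k),\qquad\varrho:=2(1-\vartheta)/\beta\in(1,2).
\end{equation}

\emph{Step 3: summation.} Set $\tilde m_k:=m_k-C_*e_k$ and $\Delta_k:=\tilde m_{k+1}-\tilde m_k$. If the constant $C_*$ is large, \eqref{incr} gives $\Delta_k\ge c(D_k+e_k)>0$. Since $\varrho>1$ and $\Delta_k$ is bounded, \eqref{grad} gives
\[
|\tilde m_k|^\varrho+|\tilde m_{k+1}|^\varrho\le C\Delta_k.
\]
Consequently $\sqrt{\Delta_k}\le C\int_{\tilde m_k}^{\tilde m_{k+1}}|t|^{-\varrho/2}dt$. For $k_0\le k<k'\le k_1$ with $k'$ finite, we deduce from \eqref{mk} that
\begin{equation}\label{sum}
\sum_{i=k}^{k'-1}\sqrt{\Delta_i}\le C\big(|\tilde m_k|^{1-\varrho/2}+|\tilde m_{k'}|^{1-\varrho/2}\big)=o(1).
\end{equation}

Let $\mathbf C_k:=\{(y,z):\ (y/|y|,0)\in F_k\}$. The radial projection of $\Sigma_k\cap\{1\le|y|\le2\}$ to $S^d$ has measure at most $C\sqrt{D_k}$, by the area formula. Along all other rays, the slice of $F_k$ does not change between the radii $1$ and $2$. Using \eqref{Fk} and \eqref{match}, we get
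\[
|(E_k\triangle\mathbf C_k)\cap Q'|+|(\mathbf C_{k+1}\triangle\mathbf C_k)\cap Q'|\le C(\sqrt{D_k}+e_k)\le C\sqrt{\Delta_k}.
\]
Hence
\begin{equation}\label{drift}
|a_{k'}-a_k|\le C\sum_{i=k}^{k'}\sqrt{\Delta_i}\qquad\text{for }k_0\le k\le k'<k_1.
\end{equation}
By \eqref{sum}, we have $a_k=o(1)$ for all $k_0\le k<k_1$. In view of \eqref{slow}, this forces $k_1=+\infty$ for a suitable $k_0$. Then $a_k$ is a Cauchy sequence, and its limit is $0$. This proves the uniqueness of the blow-down.

Finally, $\tilde m_k$ increases to $0$ and $\tilde m_{k+1}-\tilde m_k\ge c|\tilde m_k|^\varrho$. So $|\tilde m_k|\le C_uk^{-1/(\varrho-1)}$. By \eqref{sum} and \eqref{drift}, $a_k\le C_uk^{-\alpha}$ with $\alpha:=\frac{2-\varrho}{2(\varrho-1)}$. If $j=0$, summing over dyadic annuli gives \eqref{lograte}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{eight}]
If $\Theta=0$, every blow-down is $\varnothing$ or $\R^n$. Only one of the two occurs, because $R\mapsto R^{-n}|\{u>0\}\cap B_R|$ is continuous. If some blow-down is a half-space, we apply Theorem~\ref{uniq} with $j=0$.

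Otherwise let $j:=\max\{n-8,0\}$. By the fact recalled at the beginning of this section, in suitable coordinates a blow-down is $\mathcal C\times\R^j$, where $\mathcal C$ is a minimizing cone in $\R^{n-j}$. Since $n-j\le8$, the singular set of $\mathcal C$ is discrete, see \cite{Giu}. It is also invariant under dilations, so it reduces to the origin. Thus Theorem~\ref{uniq} applies.
\end{proof}

\appendix

\section{Proof of Proposition~\ref{stab}}\label{app}

We use a penalization, as in the selection principle of \cite{CL}, to enclose $G$ and a Plateau solution, up to a small volume, between two ordered sets of small mean curvature. We then control the gap between these sets scale by scale.

A set $A$ is a \emph{$\lambda$-minimizer} in $\Omega$ if $P(A,\Omega)\le P(A',\Omega)+\lambda|A\triangle A'|$ whenever $A\triangle A'\Subset\Omega$. We recall some standard facts from \cite[Chapters 21, 26 and 28]{Mag}.
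\begin{itemize}
\item Such sets satisfy uniform density estimates if $\lambda\le1$. Their regular part has mean curvature bounded by $\lambda$ in the weak sense.
\item If $\lambda_k\to0$, a subsequence of $\lambda_k$-minimizers converges to a perimeter minimizer. The perimeter measures converge weakly. The boundaries converge locally in the Hausdorff sense, and as $C^1$ graphs near regular points of the limit.
\item The singular set of a perimeter minimizer has dimension at most $n-8$. A boundary point touched by a ball from one side is regular.
\end{itemize}
Since the singular set is $\Ha^{n-2}$-null, a cutoff argument shows that each connected component of the regular part of a minimizer is itself a stationary varifold.

Fix $c_0=c_0(n)>0$ such that $c_03^n<|B_2|$, and such that $c_03^{n-1}$ is less than the area of an $(n-1)$-dimensional disc of radius $1/2$. Given $A^-\subset A^+$, we say that $B_r(x)$ is \emph{$t$-thin} if
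\[
|(A^+\setminus A^-)\cap B_r(x)|\le c_0r^n
\]
and, for both choices of sign,
\[
\Ha^{n-1}\big(\{y\in\partial A^\pm\cap B_r(x):\ \dist(y,\partial A^\mp)>tr\}\big)\le c_0r^{n-1}.
\]

\begin{lem}\label{thin}
There exist $t_0\in(0,1)$ and $C_1\ge3$, depending only on $n$, with the following property. Let $t\in(0,t_0]$, and let $A^-\subset A^+$ be $t$-minimizers in $B_3$. Assume that either
\[
\text{\rm(a)}\ \ B_3\text{ is $t$-thin},\qquad\text{or}\qquad\text{\rm(b)}\ \ |(A^+\setminus A^-)\cap(B_3\setminus B_1)|\le2t.
\]
Then every unit ball contained in $B_2$ is $C_1t$-thin.
\end{lem}

\begin{proof}
Otherwise there are counterexamples $A_k^\pm$ with $t_k\to0$ and $C_1=k$. We may assume that they all satisfy the same alternative, and that they converge to perimeter minimizers $A^-\subset A^+$.

Let $\Gamma$ be a component of the regular part of $\partial A^-\cap B_3$. We call $y\in\Gamma$ \emph{good} if there are $y_k\in\partial A_k^-$ with $y_k\to y$ and $\dist(y_k,\partial A_k^+)=O(t_k)$.

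Suppose that $y\in\Gamma$ lies in the closure of the set of good points. Then $y\in\partial A^+$. As $A^+\supset A^-$ contains a ball tangent at $y$, this point is regular for $A^+$ too. In a fixed cylinder around $y$, both $\partial A_k^\pm$ are graphs with bounded gradients. Their difference $w_k\ge0$ solves a uniformly elliptic equation in divergence form, with right-hand side bounded by $2t_k$. The Harnack inequality gives
\begin{equation}\label{harn}
\sup w_k\le C(\inf w_k+t_k)
\end{equation}
in a smaller cylinder. So $w_k=O(t_k)$ there. It follows that the good points form an open and closed subset of $\Gamma$. Near each of them the bound $O(t_k)$ is uniform, and $A^-=A^+$.

Consider the components $\Gamma$ which meet $B_{5/2}$. By the monotonicity formula they are finitely many, and each has area larger than $c_03^{n-1}$. We claim that, along a subsequence, each contains a good point.

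In case (a), we choose a compact subset of $\Gamma$ with area larger than $c_03^{n-1}$. By $C^1$ convergence and thinness, the corresponding part of $\partial A_k^-$ contains a point within $3t_k$ of $\partial A_k^+$. A subsequence of these points converges to a good point.

In case (b), $\Gamma$ contains a point $y\notin\overline{B_1}$, since a nontrivial stationary varifold cannot have compact support. Near $y$ we have $A^-=A^+$. So $w_k$ is defined there, and $\int w_k\le2t_k$. By \eqref{harn}, $y$ is good.

Thus all regular points of $\partial A^-\cap B_{5/2}$ are good. The same holds with the roles of $A^-$ and $A^+$ exchanged. In particular, $A^+\setminus A^-$ has zero perimeter in $B_{5/2}$. By (a) or (b) it does not fill this ball, so it is null there. Hence $|(A_k^+\setminus A_k^-)\cap B_2|\to0$.

Finally, take an open neighborhood $O\Subset B_{5/2}$ of the singular points in $\overline{B_2}$, with $\Ha^{n-1}(\partial A^\pm\cap\overline O)<c_0$. For large $k$ we have $\Ha^{n-1}(\partial A_k^\pm\cap O)\le c_0$. By compactness, $\dist(\cdot,\partial A_k^\mp)\le Ct_k$ on $\partial A_k^\pm\cap B_2\setminus O$, with $C$ independent of $k$. So every unit ball in $B_2$ is $Ct_k$-thin, which is a contradiction.
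\end{proof}

\begin{proof}[Proof of Proposition~\ref{stab}]
Let $\lambda:=\sqrt\tau$. We may assume that $\lambda\le t_0$. All perimeters below are taken in $B_4$.

Let $F$ minimize the perimeter among the sets which agree with $G$ outside $B_1$. Set $G^-:=G\cap F$ and $G^+:=G\cup F$. We have $P(G^-)+P(G^+)\le P(G)+P(F)$ and $P(G^\pm)\ge P(F)$. Hence $P(G^\pm)\le P(G)$.

Let $A^\pm$ minimize $P(A)+\lambda|A\triangle G^\pm|$ among the sets which agree with $G$ outside $B_3$. Since $G^-\subset G^+$, replacing $(A^-,A^+)$ by $(A^-\cap A^+,A^-\cup A^+)$ does not increase the sum of the two functionals. So we may assume that $A^-\subset A^+$. Both sets are $\lambda$-minimizers in $B_3$, and
\[
\lambda|A^\pm\triangle G^\pm|\le P(G)-P(A^\pm)\le\tau=\lambda^2.
\]
As $G^-=G^+$ outside $B_1$, alternative (b) of Lemma~\ref{thin} holds with $t=\lambda$. So $B_1(x)$ is $C_1\lambda$-thin for every $x\in B_1$.

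We now rescale and use alternative (a) repeatedly. We find that $B_{3^{-i}}(x)$ is $C_1^{i+1}\lambda$-thin as long as $C_1^i\lambda\le t_0$. For the largest such $i$, the radius $r:=3^{-i}$ satisfies $r\le C\lambda^{2\kappa}$, where $2\kappa:=\log3/\log C_1\le1$.

A thin ball is not contained in $A^+\setminus A^-$. So almost every point of $(A^+\setminus A^-)\cap B_1$ lies within $r$ of $\partial A^-\cup\partial A^+$. By the density estimates, these points have measure at most $Cr$. Therefore
\[
|G\triangle F|=|G^+\setminus G^-|\le Cr+2\lambda\le C\tau^\kappa.\qedhere
\]
\end{proof}

\end{document}
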